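\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbf{D}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\begin{document}
\title[Unstable Solutions]{Unstable solutions of compressible Euler equations without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_0$ be any smooth subsonic steady state of the barotropic compressible Euler equation on a two dimensional torus, with Coriolis and potential forces allowed. We prove that every growing mode of the linearized equation, however weak, is the leading term of a shock-free solution converging to $U_0$ as $t\to-\infty$. Moreover, linear instability implies nonlinear instability from $C^\infty$ to $L^2$, and we determine the escape time. No spectral gap and no bound on the Lyapunov exponent of the flow are assumed. The proof uses a phase space in which the acoustic and the vortical parts of a perturbation have different regularities, together with an exact symmetrizer for sound waves.
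\end{abstract}
\maketitle

\section{Introduction}

We study the barotropic compressible Euler equation on a flat two dimensional torus $\Omega$,
\[
\begin{cases}
\rho_t+\nabla\cdot(\rho v)=0,\\
v_t+(v\cdot\nabla)v+fv^\perp+\nabla(h+\Phi)=0.
\end{cases}\tag{E}
\]
Here $\rho>0$ is the density, $v$ is the velocity, $v^\perp=(-v^2,v^1)$, and the enthalpy $h=h(\rho)$ is smooth with $h'>0$. The Coriolis parameter $f$ and the potential $\Phi$ are given smooth functions on $\Omega$, which may vanish. Thus (E) covers isentropic gases as well as rotating shallow water over topography. The sound speed $c$ is defined by $c^2=\rho h'(\rho)$. We take $U=(h,v)$ as the unknown and regard $\rho$, $c$ and $\kappa\triangleq dc^2/dh$ as functions of $h$.

Let $U_0=(h_0,v_0)$ be a steady solution. A subscript $0$ marks a quantity evaluated at $U_0$. For $W=(\sigma,w)$ the linearized equation $W_t=LW$ is
\begin{equation}\label{E:lin}
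\begin{cases}
\sigma_t+v_0\cdot\nabla\sigma+w\cdot\nabla h_0+c_0^2\,\nabla\cdot w+\kappa_0(\nabla\cdot v_0)\sigma=0,\\
w_t+(v_0\cdot\nabla)w+(w\cdot\nabla)v_0+fw^\perp+\nabla\sigma=0.
\end{cases}
\end{equation}
We consider $L$ on the space of perturbations with finite energy and enstrophy,
\[
X\triangleq\{W=(\sigma,w)\in L^2(\Omega,\mathbb R^3)\mid \curl w\in L^2(\Omega)\}.
\]
The question is whether an eigenvalue of $L$ with positive real part yields solutions of (E) that leave $U_0$ in the energy norm.

For incompressible fluids this question has been studied at length. The main obstruction is the Lyapunov exponent $\mu_0$ of the vector field $v_0$, which is positive whenever $v_0$ has a hyperbolic stagnation point. In two dimensions the essential spectrum in $H^k$ fills the strip $|\re\lambda|\le|k-1|\mu_0$ \cite{SL}, so a weak eigenvalue is buried in it. Nonlinear instability in $H^k$ was proved in \cite{FSV} under a spectral gap condition. Instability in weaker norms was proved in \cite{Gre,BGS,VF} under conditions on the growth rate, and Lin \cite{Lin} removed those conditions for plane flows. Lin and Zeng \cite{LZ} constructed smooth unstable manifolds in every dimension. They assumed an exponential dichotomy in $W^{k,q}$, $k>1+\frac nq$, whose gap exceeds a multiple of $\mu_0$. Invariant manifolds have since been obtained for stratified fluids \cite{LWZ} and for classes of quasilinear equations \cite{SZ,QL}, and instability has been studied in analytic spaces \cite{Bian}. These results rest on a dichotomy, or on semigroup bounds, in spaces of regular functions.

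The arguments of \cite{Lin} and \cite{LZ} do not carry over to (E). Lin's proof uses that the vorticity determines the velocity and that smooth solutions are global. Lin and Zeng use that the incompressible equation is an ODE in Lagrangian coordinates. Sound waves destroy all three properties: they obey a quasilinear wave equation, gain no regularity, and can form shocks \cite{LS}. One must therefore prevent shocks for a time $\log\frac1\epsilon$ while the perturbation grows from size $\epsilon$ to size one, and while its high Sobolev norms may grow much faster than the unstable mode. As far as we know, no instability theorem free of conditions on $\mu_0$ was available for (E).

Our only assumptions are the following.
\begin{enumerate}
\item[(A1)] $U_0$ is a $C^\infty$ steady solution of (E).
\item[(A2)] $U_0$ is subsonic, that is, $|v_0|<c_0$ on $\Omega$.
\end{enumerate}
By Proposition \ref{P:ED} below, for each $\gamma>0$ the spectrum of $L$ in $\{\re\lambda\ge\gamma\}$ consists of finitely many eigenvalues of finite multiplicity. We call $\gamma>0$ \emph{regular} if it is not the real part of an eigenvalue. For regular $\gamma$, let $X_u$ be the real spectral subspace of the eigenvalues with $\re\lambda>\gamma$, and let $P_u$ be the spectral projection onto it. A classical solution means a $C^1$ solution.

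\begin{theorem}\label{T:main}
Assume (A1)--(A2) and let $\gamma$ be regular. There are $\alpha,\beta,\theta,\delta,C>0$ such that the following holds for every $V\in X_u$ with $|V|_X\le\delta$.
\begin{enumerate}
\item There is a classical solution $U_0+W$ of (E) on $(-\infty,0]$ such that
\[
P_uW(0)=V,\qquad |W(0)-V|_X\le C|V|_X^{1+\theta},\qquad |W(t)|_{C^{1,\alpha}}\le C|V|_Xe^{\gamma t}.
\]
\item For every $T\ge0$ there is a $C^\infty$ solution $U_0+W$ on $[-T,0]$ such that $P_uW(0)=V$, $|W(t)|_{C^{1,\alpha}}\le C|V|_Xe^{\gamma t}$, and
\[
|W(0)-V|_X\le C|V|_X\big(|V|_X^\theta+e^{-\beta T}\big),\qquad |W(-T)|_{H^k}\le C_k|V|_Xe^{-\gamma T}
\]
for all $k$. The constants $C_k$ do not depend on $T$ or $V$.
\end{enumerate}
\end{theorem}

So the unstable set of $U_0$ contains a piece which is tangent to $X_u$ and projects onto a whole ball of $X_u$. Every point of that ball is reached exactly from data that are arbitrarily small in $C^\infty$. Each individual mode is realized too, and not only the fastest one.

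\begin{theorem}\label{T:mode}
Assume (A1)--(A2), and let $V_\lambda$ be an eigenfunction of $L$ in the complexification of $X$, with eigenvalue $\lambda$ and $\re\lambda>0$. There are $t_1\in\mathbb R$, $\nu>\re\lambda$, and a classical solution $U_0+W$ of (E) on $(-\infty,t_1]$ with
\[
|W(t)-\re(e^{\lambda t}V_\lambda)|_X\le Ce^{\nu t}.
\]
\end{theorem}

Let $\lambda_*$ be the largest real part of an eigenvalue of $L$ if there is an unstable one, and $\lambda_*=0$ otherwise.

\begin{theorem}\label{T:escape}
Assume (A1)--(A2).
\begin{enumerate}
\item For each $\gamma>\lambda_*$ there are $\delta,C>0$ with the following property. The solution with smooth data $U_0+W(0)$, $|W(0)|_{H^3}=\epsilon$, remains smooth and satisfies $|W(t)|_{C^1}\le C\epsilon e^{\gamma t}$ for $0\le t\le\gamma^{-1}\log(\delta/\epsilon)$.
\item Suppose $\lambda_*>0$. Let $\mathcal S\ni U_0$ be any set of steady solutions which is bounded in $C^\infty$. There is $\delta>0$ with the following property. Let $W_0$ be smooth, with a nonzero spectral projection onto the eigenvalues of real part $\lambda_*$. For small $\epsilon$, the solution $U$ with data $U_0+\epsilon W_0$ is smooth up to a time
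\[
T_\epsilon=\lambda_*^{-1}\log\tfrac1\epsilon+O\big(\log\log\tfrac1\epsilon\big)
\]
at which $\operatorname{dist}_{L^2}(U(T_\epsilon),\mathcal S)\ge\delta$.
\end{enumerate}
\end{theorem}

When $f$ and $\Phi$ are constant, one may take for $\mathcal S$ the set of translates of $U_0$, and the instability is then orbital. The two parts of the theorem combine into a characterization.

\begin{corollary}
Under (A1)--(A2), $L$ has an unstable eigenvalue if and only if there are $\delta,C>0$ and smooth solutions $U_0+W_n$, with $\epsilon_n=|W_n(0)|_{H^3}\to0$, which reach $L^2$ distance $\delta$ from $U_0$ by the time $C\log\frac1{\epsilon_n}$.
\end{corollary}

\begin{remark}
Hyperbolic points are the typical case on a torus: if the mass flux $\rho_0v_0$ has a Morse stream function, then $\mu_0>0$. In Section \ref{S:Mach} we show that every unstable incompressible plane flow gives unstable subsonic solutions of (E) with the same velocity field. The change $(t,v,f)\to(-t,-v,-f)$ turns Theorems \ref{T:main} and \ref{T:mode} into statements about decaying modes, which then produce solutions that are shock-free for all $t\ge0$.
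\end{remark}

\begin{remark}
Our results fall short of a full analogue of \cite{LZ} in two respects. We do not prove that $V$ determines the solution in Theorem \ref{T:main}(1), so we do not claim that the unstable set is a manifold. We also prove nothing in three dimensions, where vortex stretching invalidates the estimate \eqref{E:PV}.
\end{remark}

We now outline the proof. The potential vorticity is transported, so it grows at a rate $O(\alpha)$ in $C^{2\alpha}$, and this rate is below $\gamma$ for small $\alpha$. Sound waves on a subsonic flow conserve their frequency and their wave action \cite{BG}, so they should not grow in any Sobolev norm. We therefore measure the vorticity in $C^{2\alpha}$ and the acoustic part in $H^{2+\alpha}$, which is just enough for a Lipschitz bound. The difficulty is that the vorticity has about one derivative fewer than is needed to treat it as a source for sound. We remove the harmful source by an exact change of unknowns. This is in the spirit of the wave--transport formulation of Luk and Speck \cite{LS}. An explicit symmetrizer then cancels all remaining top order terms.

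As a result the strong norm is controlled by the history of the $L^2$ norm, with an arbitrarily small exponential weight. Bootstrap estimates of this kind go back to \cite{GS,BGS,Lin}. Interpolation shows that the nonlinear remainder has order $1+\theta$ in $X$, as in the classical instability theorem of \cite{Henry}. We have no Lipschitz estimate for this remainder, so we replace the Lyapunov--Perron contraction by a degree argument of Wa\.zewski type.

\section{Proof of Theorem \ref{T:main}}

Throughout, $\D=\partial_t+v\cdot\nabla$ and $\D_0=\partial_t+v_0\cdot\nabla$. We write
\[
A=(\partial_jv^i),\qquad d=\nabla\cdot v,\qquad \omega=\curl v=\partial_1v^2-\partial_2v^1,\qquad q=\frac{\omega+f}{\rho},
\]
so that $\D h=-c^2d$ and $\D q=0$. We set $\Lambda=(-\Delta)^{1/2}$ and $R=\nabla\Lambda^{-1}$, where inverses annihilate constants. The class $\Psi^m$ consists of the classical pseudodifferential operators of order $m$ with smooth, time-independent symbols, and $\Op(a)$ denotes such an operator with principal symbol $a$. We use the standard fact that smooth solutions of (E) depend continuously on their data, and persist as long as $|U|_{C^1}$ is bounded and $\rho$ stays in a compact subset of $(0,\infty)$ \cite{Majda}.

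\subsection{Linear exponential dichotomy}

\begin{proposition}\label{P:ED}
$L$ generates a strongly continuous group on $X$, and the essential spectral radius of $e^L$ is at most $1$. Hence, for $\gamma>0$, the spectrum of $L$ in $\{\re\lambda\ge\gamma\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. If $\gamma$ is regular and $P_{cs}=I-P_u$, then for all small $\beta>0$,
\begin{equation}\label{E:ED}
|e^{tL}P_{cs}|_{L(X)}\le Ce^{(\gamma-\beta)t},\qquad |e^{-tL}P_u|_{L(X)}\le Ce^{-(\gamma+\beta)t},\qquad t\ge0.
\end{equation}
\end{proposition}

\begin{proof}
The system \eqref{E:lin} is symmetrizable hyperbolic with smooth coefficients, so $e^{tL}$ is a strongly continuous group on every $H^r$. Put
\[
\varrho=\rho_0\sigma/c_0^2,\qquad M=\rho_0w+\varrho v_0,\qquad g=(\curl w-q_0\varrho)/\rho_0 .
\]
Then \eqref{E:lin} and the linearization of $\D q=0$ read
\begin{equation}\label{E:lin2}
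\begin{gathered}
\varrho_t=-\nabla\cdot M,\qquad w_t=-\nabla(\sigma+v_0\cdot w)-q_0M^\perp-\rho_0g\,v_0^\perp,\\
\D_0g=-w\cdot\nabla q_0 .
\end{gathered}
\end{equation}
Smooth functions are dense in $X$, so the last equation shows that the group acts on $X$. The identities below extend from smooth solutions by density. Consider the usual second variation of the energy (see \cite{HMRW}),
\[
\mathcal H(W)=\int\rho_0|w|^2+2\varrho\,v_0\cdot w+\varrho\sigma\,dx .
\]
By (A2) it is equivalent to $|W|_{L^2}^2$, and \eqref{E:lin2} gives
\begin{equation}\label{E:H}
\frac{d}{dt}\mathcal H(W)=-2\int\rho_0^2\,g\,v_0^\perp\cdot w\,dx .
\end{equation}
Thus $|W|_*^2=\mathcal H(W)+\int\rho_0g^2dx$ defines an equivalent Hilbert norm on $X$.

Let $m=-\nabla\Delta^{-1}(\sigma/c_0^2)$ and $r=w-\D_0m$. By \eqref{E:lin}, $\D_0(\sigma/c_0^2)+\nabla\cdot w$ is a linear combination of components of $W$ with smooth coefficients. Also $[v_0\cdot\nabla,\nabla\Delta^{-1}]\in\Psi^{-1}$. Therefore $r$ is the sum of the divergence free part of $w$ and an operator in $\Psi^{-1}$ applied to $W$. So $W\mapsto(m,r)$ is compact from $X$ to $L^2$.

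Take a sequence of initial data converging weakly to $0$ in $X$, and fix $t>0$. Along this sequence $m(s),r(s)\to0$ in $L^2$ for each $s\in[0,t]$, boundedly in $s$. We have
\[
\D_0(g+m\cdot\nabla q_0)=-r\cdot\nabla q_0+m\cdot\D_0\nabla q_0,\qquad \nabla\cdot(\rho_0v_0)=0 .
\]
Hence $\int\rho_0g^2dx$ changes by $o(1)$ between the times $0$ and $t$. Next insert $w=\D_0m+r$ in \eqref{E:H}, integrate in time, and move $\D_0$ onto $\rho_0gv_0^\perp$. Since $g$ and $\D_0g$ are bounded in $L^2$, $\mathcal H$ also changes by $o(1)$.

In a Hilbert space the essential norm of an operator is the supremum of its limiting norms along weakly null unit sequences. So $e^{tL}$ has essential norm at most $1$ with respect to $|\cdot|_*$. The remaining assertions are standard consequences \cite[IV.2.11, V.3.1]{EN}.
\end{proof}

\subsection{The strong norm}\label{SS:Z}

Fix a regular $\gamma$ and let $\ell=1+|\nabla v_0|_{L^\infty}$. Choose
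\begin{equation}\label{E:par}
0<\alpha\le\min\Big\{\frac14,\frac{\gamma}{4\ell}\Big\},\qquad 0<\theta\le\frac{\alpha}{1+\alpha},\qquad 0<\beta<\theta\gamma,
\end{equation}
such that $(1+\theta)\gamma$ is regular and \eqref{E:ED} holds. Constants may depend on these numbers and on $U_0$, but never on the length of a time interval. Define
\[
|W|_Z\triangleq|\sigma|_{H^{2+\alpha}}+|\nabla\cdot w|_{H^{1+\alpha}}+|\curl w|_{C^{2\alpha}}+|w|_{L^2}.
\]
Let $\cM$ be the Banach algebra of pointwise multipliers of $H^\alpha$. It contains $C^{2\alpha}$ and $H^{1+\alpha}$. By the Hodge decomposition, $|W|_Z$ controls the norm of $W$ in $H^{2+\alpha}+C^{1,2\alpha}$. Hence
\begin{equation}\label{E:emb}
|W|_{C^{1,\alpha}}+|W|_{H^{1+3\alpha/2}}+|W|_\cM+|\nabla W|_\cM\le C|W|_Z\le C'|W|_{H^3}.
\end{equation}
By interpolation, for each $\varepsilon>0$,
\begin{equation}\label{E:int}
|W|_{C^1}+|W|_{H^{1+\alpha}}\le\varepsilon|W|_Z+C_\varepsilon|W|_{L^2}.
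\end{equation}
Fix $\delta_0\in(0,1]$ so small that $|W|_Z\le\delta_0$ implies $|\nabla w|_{L^\infty}\le1$ and keeps $\rho$ in a compact subset of $(0,\infty)$.

We need one commutator estimate. If $P\in\Psi^m$, $0\le r\le1$ and $0\le r+m\le1$, then
\begin{equation}\label{E:comm}
|[P,a]u|_{H^r}\le C|a|_{C^{1,\alpha}}|u|_{H^{r+m-1}}.
\end{equation}
Indeed, let $T_a$ be the paraproduct by $a$. Then $[P,T_a]$ has order $m-1$, and $a-T_a$ maps $H^s$ to $H^{s+1}$ for $-1\le s\le0$. Both have norms at most $C|a|_{C^{1,\alpha}}$ \cite[Chapters 5 and 6]{Met}. Apply the second fact with $s=r+m-1$ and with $s=r-1$.

\subsection{Equations for the acoustic variables}

The letter $\cP$ denotes any polynomial in $\nabla h$ and $A$ whose coefficients are smooth functions of $(x,h,v)$. For instance $q$, $\D v$, $\D h$ and $\D\omega$ are of this form. Define
\[
y=-\D h=c^2d,\qquad z=-\D y,\qquad G=\nabla y-\rho q\nabla^\perp h .
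\]
The second term of $G$ is of lower order. It is there to absorb a term containing $\nabla q$, which we could not control.

\begin{lemma}\label{L:eq}
Every smooth solution of (E) satisfies
\begin{gather}
z=c^2\Delta h+\cP,\qquad \nabla y=c^2\nabla d+\cP,\qquad G=\nabla y+\cP,\label{E:alg}\\
\D z=-c^2\nabla\cdot G-4c^2A:\nabla^2h-\nabla h\cdot\nabla y-3\kappa d\,z+\cP,\label{E:z}\\
\D G=-\nabla z-A^T\nabla y+\rho q\nabla^\perp y+\cP.\label{E:G}
\end{gather}
\end{lemma}

\begin{proof}
The momentum equation gives $\D A=-\nabla^2h+\cP$ and
\[
\zeta\triangleq-\D d=\Delta h+\operatorname{tr}A^2-f\omega+\nabla f\cdot v^\perp+\Delta\Phi .
\]
Since $\D c^2=-\kappa c^2d$, we have $z=c^2\zeta+\kappa c^2d^2$, and \eqref{E:alg} follows. Next,
\[
\D\Delta h=-\Delta y-2A:\nabla^2h-\Delta v\cdot\nabla h,\qquad \D\operatorname{tr}A^2=-2A:\nabla^2h+\cP,
\]
and $\D$ applied to the other terms of $\zeta$ gives $\cP$. We use $\Delta v=\nabla d+\nabla^\perp\omega$, $\omega=\rho q-f$, and $\nabla^\perp\rho\cdot\nabla h=0$ to obtain
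\[
\Delta v\cdot\nabla h=c^{-2}\nabla h\cdot\nabla y-\nabla\cdot(\rho q\nabla^\perp h)+\cP .
\]
Therefore
\[
\D\zeta=-\nabla\cdot G-4A:\nabla^2h-c^{-2}\nabla h\cdot\nabla y+\cP .
\]
Differentiating $z=c^2\zeta+\kappa c^2d^2$ gives $\D z=c^2\D\zeta-3\kappa c^2d\,\zeta+\cP$, which is \eqref{E:z}. Finally $\D\nabla y=-\nabla z-A^T\nabla y$, and $\D q=0$ gives $\D(-\rho q\nabla^\perp h)=\rho q\nabla^\perp y+\cP$. This proves \eqref{E:G}.
\end{proof}

\subsection{The acoustic energy estimate}

Let
\[
\cE(t)\triangleq|W(t)|_{H^{1+\alpha}}+|W(t)|_Z^2 .
\]
The point of the next estimate is that no term linear in the top order norm appears under the integral.

\begin{proposition}\label{P:ac}
If $U_0+W$ is a smooth solution with $|W|_Z\le\delta_0$ on $[t_0,t]$, then
\[
|\sigma(t)|_{H^{2+\alpha}}+|\nabla\cdot w(t)|_{H^{1+\alpha}}\le C\Big(|W(t_0)|_Z+\cE(t)+\int_{t_0}^t\cE(s)\,ds\Big).
\]
\end{proposition}

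\begin{proof}
Write $F_1\equiv F_2$ if $|F_1-F_2|_{H^\alpha}\le C\cE$. This relation is preserved by operators in $\Psi^0$ and by multiplication by functions bounded in $\cM$. A tilde denotes the difference from the steady value, as in $\tilde z=z-z_0$.

\emph{Step 1: top order terms.} The difference $\tilde\cP$ is a sum of components of $W$ and $\nabla W$ multiplied by functions bounded in $\cM$. So \eqref{E:emb} gives
\[
\tilde\cP\equiv0,\qquad |\tilde\cP|_\cM\le C|W|_Z .
\]
Put $\eta=-R\cdot\tilde G$, so that $\nabla\cdot\tilde G=-\Lambda\eta$. Since $\nabla\tilde y=-R(R\cdot\nabla\tilde y)$, we obtain from \eqref{E:alg}
\begin{equation}\label{E:rel}
\tilde z\equiv c_0^2\Delta\sigma,\qquad R\eta\equiv\tilde G\equiv\nabla\tilde y\equiv c_0^2\nabla(\nabla\cdot w).
\end{equation}
In particular
\[
|\tilde z|_{H^\alpha}+|\eta|_{H^\alpha}\le C|W|_Z,\qquad |\tilde z|_{H^{\alpha-1}}+|\eta|_{H^{\alpha-1}}\le C\cE .
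\]
By the second bound, an operator in $\Psi^0$ acting on $\tilde z$ or $\eta$ is determined modulo $\equiv$ by its principal symbol. By the first, if $F$ is one of $\nabla^2h$, $\nabla y$, $z$, then $\cP F-\cP_0F_0\equiv\cP_0\tilde F$.

Introduce the symbols
\[
\hat\xi=\xi/|\xi|,\qquad S=\hat\xi\cdot A_0\hat\xi,\qquad c_\xi=\hat\xi\cdot\nabla c_0,\qquad h_\xi=\hat\xi\cdot\nabla h_0 .
\]
By \eqref{E:rel}, $c_0^2A_0:\nabla^2\sigma\equiv\Op(S)\tilde z$. Subtract from \eqref{E:z} its steady version and use $w\cdot\nabla z_0\equiv0$. This gives
\begin{equation}\label{E:zt}
\D\tilde z\equiv c^2\Lambda\eta-\Op(4S+3\kappa_0d_0)\tilde z-\Op(ih_\xi)\eta .
\end{equation}
The coefficient $c^2$ of the first order term is the exact one. In the same way \eqref{E:G} gives
\[
\D\tilde G\equiv-\nabla\tilde z-A_0^TR\eta+\rho_0q_0R^\perp\eta .
\]
Now $\D\eta=-R\cdot\D\tilde G-[v\cdot\nabla,R]\cdot\tilde G$. By \eqref{E:comm} with $(m,r)=(0,\alpha)$ we have $[w\cdot\nabla,R]\cdot\tilde G\equiv0$. The symbol of $R$ is $i\hat\xi$. The principal symbol of $[v_0\cdot\nabla,R]$ is a derivative of $i\hat\xi$, so it is orthogonal to $\hat\xi$, and so is the symbol of $R^\perp$. Hence
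\begin{equation}\label{E:eta}
\D\eta\equiv-\Lambda\tilde z-\Op(S)\eta .
\end{equation}

\emph{Step 2: diagonalization.} Let $\psi=\tilde z+ic\eta$. We have $\D c=-\frac12\kappa cd$ and
\[
c^2\Lambda\eta-ic\Lambda\tilde z=-ic\Lambda\psi-c[\Lambda,c]\eta .
\]
The principal symbol of $[\Lambda,c_0]$ is $-ic_\xi$. Since $\Lambda=-R\cdot\nabla$, \eqref{E:emb} and \eqref{E:comm} give
\[
[\Lambda,\tilde c]\eta=-R\cdot(\eta\nabla\tilde c)-[R,\tilde c]\cdot\nabla\eta\equiv0 .
\]
So \eqref{E:zt} and \eqref{E:eta} yield
\[
(\D+ic\Lambda)\psi\equiv-\Op(4S+3\kappa_0d_0)\tilde z+\Op\Big(c_\xi-\frac{h_\xi}{c_0}-S-\frac12\kappa_0d_0\Big)(ic\eta).
\]
The functions $\tilde z$ and $\eta$ are real, so $2\tilde z=\psi+\bar\psi$ and $2ic\eta=\psi-\bar\psi$. Thus
\[
(\D+ic\Lambda)\psi\equiv\Op(a)\psi+\Op(b)\bar\psi,
\]
where $b$ is a symbol of order zero and
\begin{equation}\label{E:a}
2a=c_\xi-\frac{h_\xi}{c_0}-5S-\frac72\kappa_0d_0 .
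\end{equation}
To remove $\bar\psi$, let $K=\Op\big(-b/(2ic_0|\xi|)\big)\in\Psi^{-1}$. The conjugate equation for $\bar\psi$ gives
\[
(\D+ic\Lambda)K\bar\psi\equiv[v\cdot\nabla,K]\bar\psi+i(Kc\Lambda+c\Lambda K)\bar\psi\equiv-\Op(b)\bar\psi .
\]
Here the terms containing $w$ or $\tilde c$ are bounded by $C|W|_Z^2$, because $C^{1,\alpha}$ multiplies both $H^{\alpha-1}$ and $H^\alpha$. Hence $\chi=\psi+K\bar\psi$ satisfies
\begin{equation}\label{E:chi}
\chi\equiv\psi,\qquad(\D+ic\Lambda)\chi\equiv\Op(a)\chi .
\end{equation}

\emph{Step 3: the symmetrizer.} Let $\tau=v_0\cdot\xi+c_0|\xi|$ be the frequency of sound waves, and let $H=\partial_\xi\tau\cdot\partial_x-\partial_x\tau\cdot\partial_\xi$ be its Hamiltonian vector field. By (A2), $\tau$ is comparable to $|\xi|$. Define $p>0$ by
\[
p^2=\rho_0\,c_0^{-7}\,|\xi|^{-5}\,\tau^{5+2\alpha}.
\]
Then $P=\Op(p)\in\Psi^\alpha$ is elliptic. Using $v_0\cdot\nabla h_0=-c_0^2d_0$, one computes $H\tau=0$ and
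\[
H\log\rho_0=-d_0+\frac{h_\xi}{c_0},\qquad H\log c_0=c_\xi-\frac12\kappa_0d_0,\qquad H\log|\xi|=-S-c_\xi .
\]
Together with \eqref{E:a}, these give the cancellation
\begin{equation}\label{E:cancel}
H\log p^2+2a+d_0+c_\xi=0 .
\end{equation}

Let $\phi=P\chi$. The principal symbol of $[v_0\cdot\nabla+ic_0\Lambda,P]$ is $Hp$. By \eqref{E:comm} with $(m,r)=(\alpha,0)$,
\[
\big|[w\cdot\nabla+i\tilde c\Lambda,P]\chi\big|_{L^2}\le C|W|_Z^2 .
\]
So \eqref{E:chi} implies
\[
(\D+ic\Lambda)\phi=\Op(H\log p+a)\phi+O_{L^2}(\cE).
\]
The sum of $v\cdot\nabla+ic\Lambda$ and its adjoint is $-d+i[c,\Lambda]$. By \eqref{E:comm} with $(m,r)=(1,0)$, this equals $-\Op(d_0+c_\xi)$ up to an operator of norm $C|W|_Z$ on $L^2$. Also $|\phi|_{L^2}\le C|W|_Z$ and $|\phi|_{H^{-1}}\le C\cE$. Therefore
\[
\frac d{dt}|\phi|_{L^2}^2=\re\big\langle\Op(H\log p^2+2a+d_0+c_\xi)\phi,\phi\big\rangle+O(\cE|\phi|_{L^2})\le C\cE|\phi|_{L^2}
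\]
by \eqref{E:cancel}. Thus $|\phi(t)|_{L^2}\le C|W(t_0)|_Z+C\int_{t_0}^t\cE\,ds$. By the ellipticity of $P$, \eqref{E:chi} and \eqref{E:rel}, the left side of the asserted inequality is at most $C(|\phi(t)|_{L^2}+\cE(t))$.
\end{proof}

\subsection{Control of the strong norm by the energy norm}

For a solution on $[-T,0]$ we write
\[
N\triangleq\max_{-T\le t\le0}e^{-\gamma t}|W(t)|_Z .
\]

\begin{proposition}\label{P:slave}
There is $\delta_1\in(0,\delta_0]$ such that every smooth solution on $[-T,0]$ with $N\le\delta_1$ satisfies
\[
N\le C\Big(e^{\gamma T}|W(-T)|_Z+\max_{-T\le t\le0}e^{-\gamma t}|W(t)|_{L^2}\Big).
\]
\end{proposition}

\begin{proof}
We have $\D\tilde q=-w\cdot\nabla q_0$. The flow of $v$ over a time $s$ has Lipschitz constant at most $e^{\ell|s|}$, and $2\alpha\ell\le\gamma/2$. Integration along trajectories gives
\begin{equation}\label{E:PV}
|\tilde q(t)|_{C^{2\alpha}}\le e^{\gamma(t+T)/2}|\tilde q(-T)|_{C^{2\alpha}}+C\int_{-T}^te^{\gamma(t-s)/2}|w(s)|_{C^1}\,ds .
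\end{equation}
Moreover $\curl w=\rho\tilde q+q_0\tilde\rho$. Combine this with Proposition \ref{P:ac} and put $\cE_1=\cE+|W|_{C^1}$. We obtain
\[
|W(t)|_Z\le C\Big(e^{\gamma(t+T)/2}|W(-T)|_Z+\cE_1(t)+\int_{-T}^te^{\gamma(t-s)/2}\cE_1(s)\,ds\Big).
\]
Multiplying by $e^{-\gamma t}$ gives
\[
N\le Ce^{\gamma T}|W(-T)|_Z+C\max_te^{-\gamma t}\cE_1(t).
\]
By \eqref{E:int}, $\cE_1\le(\varepsilon+\delta_1)|W|_Z+C_\varepsilon|W|_{L^2}$. Take $\varepsilon$ and $\delta_1$ small and absorb the first term.
\end{proof}

\subsection{Cone estimates}

\begin{lemma}\label{L:rem}
If $U_0+W$ is a smooth solution on $[s,s']$, $s'-s\le1$, and $n=\max_{[s,s']}|W|_Z\le\delta_0$, then
\[
\big|W(s')-e^{(s'-s)L}W(s)\big|_X\le Cn^{1+\theta}.
\]
\end{lemma}

\begin{proof}
We have $|W_t-LW|\le C|W|(|W|+|\nabla W|)$ pointwise. By Duhamel's formula the difference is $O(n^2)$ in $L^2$. Each of its two terms is $O(n)$ in $H^{1+\alpha}$. By interpolation it is $O(n^{1+\alpha/(1+\alpha)})$ in $H^1\subset X$.
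\end{proof}

Split $P_u=P_1+P_2$, where $P_1$ corresponds to the eigenvalues with $\gamma<\re\lambda<(1+\theta)\gamma$, and $P_2$ to those with $\re\lambda>(1+\theta)\gamma$.

\begin{lemma}\label{L:cone}
There is $\delta_2\in(0,\delta_1]$ such that every smooth solution on $[-T,0]$ with $N\le\delta_2$ satisfies, for $-T\le t\le0$,
\begin{align}
|P_{cs}W(t)|_X&\le Ce^{(\gamma-\beta)(t+T)}|W(-T)|_X+C(Ne^{\gamma t})^{1+\theta},\label{E:cs}\\
|P_uW(t)|_X&\le Ce^{(\gamma+\beta)t}\big(|P_uW(0)|_X+N^{1+\theta}\big),\label{E:u}\\
|P_1W(t)-e^{(t+T)L}P_1W(-T)|_X&\le C(Ne^{\gamma t})^{1+\theta},\label{E:P1}\\
|P_2W(t)-e^{tL}P_2W(0)|_X&\le C(Ne^{\gamma t})^{1+\theta},\label{E:P2}\\
N&\le C\big(|P_uW(0)|_X+e^{\gamma T}|W(-T)|_Z\big).\label{E:N}
\end{align}
\end{lemma}

\begin{proof}
Let $-T\le s\le s'\le0$. Choose $s=s_0\le\dots\le s_J=s'$ with steps of length at most one, all but one of which have length one. By Lemma \ref{L:rem},
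\[
W(s')=e^{(s'-s)L}W(s)+\sum_{j=1}^Je^{(s'-s_j)L}R_j,\qquad |R_j|_X\le C(Ne^{\gamma s_j})^{1+\theta}.
\]
Take $(s,s')=(-T,t)$ and apply $P_{cs}$ or $P_1$. On both subspaces the forward growth rate is less than $(1+\theta)\gamma$, so the sums are geometric. This gives \eqref{E:cs} and \eqref{E:P1}.

Next take $(s,s')=(t,0)$ and solve for the unstable part:
\[
P_uW(t)=e^{tL}P_uW(0)-\sum_je^{(t-s_j)L}P_uR_j .
\]
By \eqref{E:ED} and $\beta<\theta\gamma$, the sum is at most
\[
CN^{1+\theta}e^{(\gamma+\beta)t}\sum_je^{(\theta\gamma-\beta)s_j}\le CN^{1+\theta}e^{(\gamma+\beta)t}.
\]
This is \eqref{E:u}. On the range of $P_2$ the backward decay rate exceeds $(1+\theta)\gamma$, and the same formula gives \eqref{E:P2}.

Finally insert \eqref{E:cs} and \eqref{E:u} in Proposition \ref{P:slave}. This yields \eqref{E:N} with an extra term $CN^{1+\theta}$, which is absorbed when $\delta_2$ is small.
\end{proof}

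\subsection{Construction of the unstable solutions}

We may assume $X_u\ne\{0\}$. Since smooth functions are dense in $X$, there is a finite dimensional space $Y\subset C^\infty$ such that $P_u:Y\to X_u$ is an isomorphism. For a solution on $[-T,0]$, let $\Theta$ be one of the two quantities
\begin{equation}\label{E:Theta}
P_uW(0)\qquad\text{or}\qquad e^{TL}P_1W(-T)+P_2W(0).
\end{equation}

\begin{proposition}\label{P:shoot}
For either choice of $\Theta$ there are $\delta,C>0$ with the following property. For all $T\ge0$ and $V\in X_u$ with $|V|_X\le\delta$, there is a smooth solution on $[-T,0]$ with
\[
\Theta=V,\qquad N\le\min\{\delta_2,C|V|_X\},\qquad |W(-T)|_{H^k}\le C_k|V|_Xe^{-(\gamma+\beta)T}\quad\text{for all }k.
\]
\end{proposition}

\begin{proof}
Suppose first that $W(-T)\in Y$ and $N\le\delta_2$. By \eqref{E:P1}, $|\Theta-P_uW(0)|_X\le CN^{1+\theta}$. All norms on $Y$ are equivalent to $|P_u\cdot|_X$, so \eqref{E:u} gives
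\begin{equation}\label{E:data}
|W(-T)|_{H^k}\le C_ke^{-(\gamma+\beta)T}\big(|\Theta|_X+N^{1+\theta}\big).
\end{equation}
With \eqref{E:N} and \eqref{E:emb} this implies $N\le C(|\Theta|_X+N^{1+\theta})$. Hence there are $\delta_*\in(0,\delta_2]$ and $C_*$, independent of $T$, such that
\begin{equation}\label{E:proper}
W(-T)\in Y\ \text{ and }\ N\le\delta_*\qquad\Longrightarrow\qquad N\le C_*|\Theta|_X .
\end{equation}

Fix $T_1>0$. For $T\in[0,T_1]$ and $W_0\in Y$, solve (E) with $W(-T)=W_0$. Let $\mathcal O\subset[0,T_1]\times Y$ be the set of pairs $(T,W_0)$ for which the solution exists on $[-T,0]$ and $N<\delta_*$. This set is bounded. By continuous dependence it is relatively open.

At a point of $\overline{\mathcal O}$, continuous dependence gives $|W(t)|_Z\le\delta_*$ for all $t\le0$ in the interval of existence. So the solution exists on all of $[-T,0]$. Thus $N$ and $\Theta$ are continuous on $\overline{\mathcal O}$, and $N=\delta_*$ on the relative boundary of $\mathcal O$. By \eqref{E:proper}, $|\Theta|_X\ge\delta_*/C_*$ on that boundary.

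Let $|V|_X\le\delta\triangleq\delta_*/(2C_*)$, and let $\mathcal O_T\subset Y$ be the slice of $\mathcal O$ at $T$. By the generalized homotopy invariance of the Brouwer degree \cite[Chapter 13]{Zei}, $\deg(\Theta,\mathcal O_T,V)$ depends neither on $T$ nor on $V$. For $T=0$ the slice is a ball around $0$ and $\Theta=P_u|_Y$ is a linear isomorphism, so the degree is $\pm1$. Hence $\Theta=V$ has a solution in each $\mathcal O_T$. The estimates follow from \eqref{E:proper} and \eqref{E:data}.
\end{proof}

Apply Proposition \ref{P:shoot} with $\Theta=P_uW(0)$. By \eqref{E:cs} at $t=0$,
\[
|W(0)-V|_X\le Ce^{-2\beta T}|V|_X+C|V|_X^{1+\theta}.
\]
Together with \eqref{E:emb}, this proves part (2) of Theorem \ref{T:main}.

Now let $T\to\infty$. The solutions are bounded in $C^{1,\alpha}\cap H^{1+\alpha}$, and by (E) they are uniformly Lipschitz in time with values in $L^\infty$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges in $C^1(\Omega)$, locally uniformly in $t\le0$. By (E) the time derivatives converge too, so the limit is a classical solution. The convergence also holds in $X$, and the bounds pass to the limit. This proves part (1) and completes the proof of Theorem \ref{T:main}.

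\section{Single modes and the escape time}

Let $\nu_0>0$ be the real part of an eigenvalue. We choose the parameters \eqref{E:par} in the following order.
\begin{itemize}
\item Take $\alpha=\min\{\frac14,\frac{\nu_0}{8\ell}\}$.
\item Take $\theta$ so small that no eigenvalue has real part in $(\nu_0,(1+\theta)\nu_0]$.
\item Take $\gamma\in(\nu_0/2,\nu_0)$ so close to $\nu_0$ that $(1+\theta)\gamma>\nu_0$ and no eigenvalue has real part in $[\gamma,\nu_0)$.
\end{itemize}
Then $P_1$ is the spectral projection for the eigenvalues with real part exactly $\nu_0$.

\begin{proof}[Proof of Theorem \ref{T:mode}]
Let $\nu_0=\re\lambda$ and $V=\re(e^{\lambda t_1}V_\lambda)$, with $t_1$ so negative that $|V|_X\le\delta$. Then $P_1V=V$. Apply Proposition \ref{P:shoot} with the second choice in \eqref{E:Theta}. The resulting solution satisfies $e^{TL}P_1W(-T)=V$ and $P_2W(0)=0$. By \eqref{E:cs}, \eqref{E:P1} and \eqref{E:P2},
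\[
|W(t)-e^{tL}V|_X\le Ce^{(1+\theta)\gamma t}+Ce^{(\gamma-\beta)t}e^{-2\beta T}.
\]
Let $T\to\infty$ as above and translate time by $t_1$. The theorem follows with $\nu=(1+\theta)\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:escape}]
For a solution starting at time $0$, set
\[
N(t)=\max_{0\le s\le t}e^{\gamma(t-s)}|W(s)|_Z .
\]
This function is continuous. As long as $N(t)\le\delta_2$, the solution stays smooth and Lemma \ref{L:cone} applies after a translation in time.

(1) For $\gamma>\lambda_*$ we have $P_u=0$. So \eqref{E:N} reads $N(t)\le Ce^{\gamma t}|W(0)|_Z$ as long as $N(t)\le\delta_2$. A continuity argument and \eqref{E:emb} give the claim.

(2) Choose the parameters as above with $\nu_0=\lambda_*$, so that $P_u=P_1$. Let $\delta_3\le\delta_2$ be a small constant independent of $W_0$. Let $T_\epsilon\le\infty$ be the first time at which $N(t)=\delta_3$. Before that time, \eqref{E:P1} gives
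\begin{equation}\label{E:follow}
|P_uW(t)-\epsilon e^{tL}P_uW_0|_X\le C\delta_3^{1+\theta}.
\end{equation}
By the Jordan form on $X_u$, there are positive constants $C_1,C_2$ depending on $W_0$ such that
\begin{equation}\label{E:Jordan}
C_1e^{\lambda_*t}\le|e^{tL}P_uW_0|_X\le C_2(1+t)^{\dim X_u}e^{\lambda_*t},\qquad t\ge0 .
\end{equation}
Since $|P_uW(t)|_X\le C\delta_3$, it follows that $T_\epsilon\le\lambda_*^{-1}\log\frac1\epsilon+O(1)$. As $\gamma<\lambda_*$, we get $\epsilon e^{\gamma T_\epsilon}\to0$. Now \eqref{E:N} shows that, for small $\epsilon$,
\begin{equation}\label{E:low}
|P_uW(T_\epsilon)|_X\ge\delta_3/C .
\end{equation}
For small $\delta_3$, \eqref{E:follow} and \eqref{E:low} give $\epsilon|e^{T_\epsilon L}P_uW_0|_X\ge\delta_3/(2C)$. With \eqref{E:Jordan} this proves the formula for $T_\epsilon$.

It remains to bound the distance to $\mathcal S$. Let $U_0+W_s\in\mathcal S$ satisfy $|W(T_\epsilon)-W_s|_{L^2}\le\delta_3$. Then $|W_s|_{L^2}\le C\delta_3$. Since $\mathcal S$ is bounded in every $H^k$, interpolation gives $|W_s|_Z^{1+\theta}\le C\delta_3^{1+\theta/2}$. Apply Lemma \ref{L:rem} to the time-independent solution $W_s$ and use that $I-e^L$ is invertible on $X_u$. We obtain
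\[
|P_uW_s|_X\le C\delta_3^{1+\theta/2}.
\]
For small $\delta_3$, comparison with \eqref{E:low} gives $|W(T_\epsilon)-W_s|_{H^1}\ge\delta_3/C'$. The same difference is bounded in $H^{1+\alpha}$. By interpolation its $L^2$ norm is bounded below by a positive constant, independent of $\epsilon$, $W_0$ and $W_s$.
\end{proof}

\section{Flows at low Mach number}\label{S:Mach}

In this section we produce unstable flows satisfying (A1)--(A2). Let $v_0$ be a smooth steady solution of the incompressible Euler equation on $\Omega$, with pressure $p_0$. Take $f=0$, $\Phi=p_0$ and $h=c^2\log\rho$ with a constant $c$. Then $(\rho,v)=(1,v_0)$ is a steady solution of (E), and it is subsonic for $c>|v_0|_{L^\infty}$. Denote the operator in \eqref{E:lin} by $L_c$. Let $L_\infty$ be the linearized incompressible operator on the divergence free fields in $H^1$. Conditions under which $L_\infty$ has unstable eigenvalues, including for flows with hyperbolic stagnation points, can be found in \cite{FVY,Lin2}.

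\begin{proposition}
If $\lambda_0$ is an eigenvalue of $L_\infty$ with $\re\lambda_0>0$, then for large $c$ the operator $L_c$ has an eigenvalue $\lambda_c$, and $\lambda_c\to\lambda_0$ as $c\to\infty$.
\end{proposition}

\begin{proof}
In terms of the vorticity and the mean velocity, $L_\infty$ is a compact perturbation of a skew-adjoint operator. So $\lambda-L_\infty$ is Fredholm of index zero for $\re\lambda>0$, and $\lambda_0$ is an isolated eigenvalue. We can therefore choose a smooth divergence free field $F$ outside the range of $\lambda_0-L_\infty$. Let $B\subset\{\re\lambda>0\}$ be any closed disc centered at $\lambda_0$ which contains no other eigenvalue of $L_\infty$.

Suppose that $L_c$ has no eigenvalue in $B$ along a sequence $c\to\infty$. By Proposition \ref{P:ED}, $(\sigma,w)=(\lambda-L_c)^{-1}(0,F)$ is holomorphic in $\lambda$ near $B$. We estimate it uniformly in $c$ and $\lambda\in B$. The last equation of \eqref{E:lin2} becomes
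\[
(\lambda+v_0\cdot\nabla)g=\curl F-w\cdot\nabla q_0,
\]
so $|g|_{L^2}\le C(1+|w|_{L^2})$. For large $c$ we have $2\mathcal H\ge|w|_{L^2}^2+c^2|\varrho|_{L^2}^2$. The identity \eqref{E:H}, with the source $F$ included, then gives $c|\varrho|_{L^2}\le C(1+|w|_{L^2})$. Moreover
\[
\nabla\cdot w=-\lambda\varrho-\nabla\cdot(\varrho v_0),\qquad \curl w=g+q_0\varrho .
\]
Hence the gradient part of $w/(1+|w|_{L^2})$ tends to zero in $L^2$, while its divergence free part is bounded in $H^1$.

If $|w|_{L^2}$ were unbounded for $\lambda\in\partial B$, a subsequence of $w/(1+|w|_{L^2})$ would converge in $L^2$ to an eigenfunction of $L_\infty$ with eigenvalue on $\partial B$. This is excluded. By the maximum principle, $w$ is therefore bounded at $\lambda=\lambda_0$. A subsequence converges to a divergence free field $w\in H^1$ with $(\lambda_0-L_\infty)w=F$, contrary to the choice of $F$.
\end{proof}

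Theorems \ref{T:main}--\ref{T:escape} thus apply to all these flows for large $c$, whatever the ratio of $\re\lambda_0$ to the Lyapunov exponent of $v_0$.

\begin{thebibliography}{99}
\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss, Stable and unstable ideal plane flows, Chinese Ann. Math. Ser. B 23 (2002), 149--164.
\bibitem{Bian} D. Bian, From linear to nonlinear instabilities with application to plasma columns, arXiv:2606.15824.
\bibitem{BG} F. Bretherton, C. Garrett, Wavetrains in inhomogeneous moving media, Proc. Roy. Soc. London Ser. A 302 (1968), 529--554.
\bibitem{EN} K.-J. Engel, R. Nagel, One-parameter semigroups for linear evolution equations, Springer, 2000.
\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, Nonlinear instability in an ideal fluid, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 187--209.
\bibitem{FVY} S. Friedlander, M. Vishik, V. Yudovich, Unstable eigenvalues associated with inviscid fluid flows, J. Math. Fluid Mech. 2 (2000), 365--380.
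\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.
\bibitem{GS} Y. Guo, W. Strauss, Instability of periodic BGK equilibria, Comm. Pure Appl. Math. 48 (1995), 861--894.
\bibitem{Henry} D. Henry, Geometric theory of semilinear parabolic equations, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HMRW} D. Holm, J. Marsden, T. Ratiu, A. Weinstein, Nonlinear stability of fluid and plasma equilibria, Phys. Rep. 123 (1985), 1--116.
\bibitem{Lin} Z. Lin, Nonlinear instability of ideal plane flows, Int. Math. Res. Not. 2004, no. 41, 2147--2178.
\bibitem{Lin2} Z. Lin, Some stability and instability criteria for ideal plane flows, Comm. Math. Phys. 246 (2004), 87--112.
\bibitem{LWZ} Z. Lin, Y. Wang, C. Zeng, Unstable manifolds of stratified Euler equations, arXiv:2608.05370.
\bibitem{LZ} Z. Lin, C. Zeng, Unstable manifolds of Euler equations, Comm. Pure Appl. Math. 66 (2013), 1803--1836; arXiv:1112.4525.
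\bibitem{LS} J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity, Invent. Math. 214 (2018), 1--169.
\bibitem{Majda} A. Majda, Compressible fluid flow and systems of conservation laws in several space variables, Springer, 1984.
\bibitem{Met} G. M\'etivier, Para-differential calculus and applications to the Cauchy problem for nonlinear systems, Edizioni della Normale, Pisa, 2008.
\bibitem{SZ} J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
\bibitem{SL} R. Shvidkoy, Y. Latushkin, The essential spectrum of the linearized 2D Euler operator is a vertical band, Contemp. Math. 327 (2003), 299--304.
\bibitem{QL} Unstable manifolds for quasi-linear PDEs with applications to water waves, preprint, arXiv:2612.50974.
\bibitem{VF} M. Vishik, S. Friedlander, Nonlinear instability in two dimensional ideal fluids: the case of a dominant eigenvalue, Comm. Math. Phys. 243 (2003), 261--273.
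\bibitem{Zei} E. Zeidler, Nonlinear functional analysis and its applications I: Fixed-point theorems, Springer, 1986.
\end{thebibliography}
\end{document}
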